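\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\pr}{\par\vspace{2mm}\noindent[{\bf Proof}]\quad}
\newcommand{\prend}{\hfill\rule{3pt}{6pt}\par\vspace{3mm}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CA}{{\cal A}}
\newcommand{\CN}{{\cal N}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\tD}{\tilde D}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prn}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{rmk}{Remark}

\begin{document}
\title{Convergence of conformal perturbation theory for non-unitary
theories satisfying $C_2$-cofiniteness}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The perturbation series of a two-dimensional conformal field theory by a
relevant field is expected to converge in finite volume. We prove this, for
couplings of compact support in the plane, for all theories that are finitely
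generated over $C_2$-cofinite chiral algebras. We assume neither unitarity nor
rationality, and negative dimensions and logarithms are allowed. For every field
of dimension $\Delta<2$, the renormalized series is an entire function of order
at most $2/(2-\Delta)$. The main step is a bound on $n$-point functions whose
constant is only exponential in $n$.

As an application, we show that the partition function of the scaling Lee--Yang
model on the sphere is entire, as Al.~Zamolodchikov predicted, and has order at
most $5/6$.
\end{abstract}

\section{Introduction}

Many two-dimensional quantum field theories are defined by perturbing a conformal
field theory by a field $\phi$ of scaling dimension $\Delta<2$. Their correlation
functions are formal series
\[
\sum_{n\ge0}\frac{(-\lambda)^n}{n!}\int g(z_1)\cdots g(z_n)\,
\langle\phi(z_1)\cdots\phi(z_n)\cdots\rangle\,d^2z_1\cdots d^2z_n ,\tag{1.1}
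\]
where $g$ confines the interaction to a finite volume and the integrals are
renormalized if they diverge. Convergence of such series is commonly taken for
granted in physics (see \cite[\S4.2]{R}). The standard test case is the Lee--Yang
model, which is not unitary. Al.~Zamolodchikov \cite{Za} concluded from numerical
computations that its partition function on the sphere is entire in $\lambda$, and
he used this to extrapolate to large volume. Similar evidence for the Ising model
is given in \cite{GM}.

The rigorous results known to us concern more special situations. For the
sine-Gordon model we have the work of Fr\"ohlich \cite{F} for $\Delta<1$, and of
Dimock and Hurd \cite{DH} for $\Delta<2$ and small coupling. Constantinescu and
Flume \cite{CF} studied strongly relevant perturbations, which need no
renormalization. The difficulty in general is that the $n$-th term of (1.1)
contains an $n$-point function, so that one needs an estimate uniform in $n$. For
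the free boson and the Ising model this is provided by Onsager's inequality (see
\cite{JSW}). A general non-unitary theory has neither explicit formulas nor a
positive inner product. Its $n$-point functions do satisfy differential equations
with regular singular points, by Huang \cite{H} and, in the logarithmic case,
Miyamoto \cite{M2}. However, these equations are constructed for each $n$
separately.

The first part of this paper shows that $C_2$-cofiniteness supplies the missing
uniformity. A {\bf full theory} means a system of correlation functions on a
finitely generated module for two $C_2$-cofinite vertex operator algebras
(Definition 2.2).\\

\noindent{\bf Main Theorem} [Th.\ 3.5, Th.\ 5.2, Th.\ 6.1]\quad{\it In a full
theory the following hold.

(1) Suppose that $L(0)+\bar L(0)$ is semisimple with least eigenvalue $-\kappa$.
For fields $u_j$ of dimensions $\Delta_j$, taken from a fixed finite set, and
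$n\ge2$ points in the unit disc,
\[
|\langle u_1(z_1)\cdots u_n(z_n)\rangle|\le C^n(n!)^{-\kappa/2}
\prod_j\Big(\min_{i\ne j}|z_i-z_j|\Big)^{-\Delta_j-\kappa}.
\]
There is a corresponding bound in the logarithmic case.

(2) Every field of dimension $\Delta<2$ has a local renormalization such that, for
every $g\in C_c^\infty(\C)$, the series (1.1) is an entire function of $\lambda$ of
order at most $2/(2-\Delta)$. Arbitrary further fields may be inserted outside the
support of $g$.}\\

On the sphere we obtain Zamolodchikov's prediction, together with its analogue for
the other non-unitary minimal models.\\

\noindent{\bf Theorem 6.2}\quad{\it Perturb a diagonal non-unitary Virasoro minimal
model by its field of lowest dimension $\Delta$. The partition function on the
round sphere is entire and satisfies
$|Z(\lambda)|\le C\exp(C|\lambda|^{2/(2-\Delta)})$.}\\

As in \cite{H} and \cite[Lemma 3.1]{M2}, we lower the degrees of the fields by Ward
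identities. Those papers use the modes $a(-1)$, whose kernel $(z_i-z_j)^{-1}$ is
not summable over a lattice of points. $C_2$-cofiniteness allows us to use only
modes $a(-m)$ with $m$ large. The resulting differential equation has coefficients
bounded independently of $n$, and so the two closest points can be fused at a
bounded cost. For the renormalization we follow the inductive scheme of Epstein and
Glaser \cite{EG}, \cite{NST}, with an identity from the theory of higher Zhu
algebras \cite{DLM} in place of Wick's theorem. The final count of connected
clusters is of the kind used in constructive field theory, for example in
\cite{DH}. We make no claim about the infinite volume limit.

In \S2 we fix the setting, and in \S3 we prove the bound on $n$-point functions.
The renormalization is constructed in \S4 and \S5. In \S6 we sum the series.

\section{Fundamental concepts}

Let $V$ and $\bar V$ be $C_2$-cofinite vertex operator algebras of CFT type, with
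Virasoro operators $L(n)$ and $\bar L(n)$. We write $Y(a,z)=\sum a(k)z^{-k-1}$. Let
$F$ be a finitely generated weak $V\otimes\bar V$-module containing
$V\otimes\bar V$, and set $D=L(0)+\bar L(0)$. We use two facts from \cite{M1}. The
second extends results of \cite{GN} and \cite{B}.

(i) $F$ has finite length and is the direct sum of finite dimensional generalized
eigenspaces $F_\mu$ of $D$. The {\bf dimensions} $\mu$ are rational, bounded below,
and lie in finitely many classes modulo $\Z$. The nilpotent part $D_{\rm nil}$ of
$D$ commutes with all modes, and $D_{\rm nil}^{k_0}=0$ for some $k_0$.

(ii) If a set of homogeneous vectors spans $V$ modulo $C_2(V)$, then the weak
$V$-module generated by a vector $w$ is spanned by the vectors
$a_1(n_1)\cdots a_k(n_k)w$ with $a_i$ in that set and $n_1<\cdots<n_k$.

Choose such finite sets for $V$ and $\bar V$, and let $S$ be their union with the
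vacuum removed. Let $H\ge1$ be an integer bounding the weights in $S$.

Fix $\kappa$ such that $\mu+\kappa\ge0$ for every dimension $\mu$, with strict
inequality if $D_{\rm nil}F_\mu\ne0$. Then $\kappa\ge0$. Set $\tD=D+\kappa$, and
call $|u|=\mu+\kappa$ the {\bf degree} of $u\in F_\mu$. We give $F$ the
$\ell^1$-norm of a homogeneous basis. By rescaling a Jordan basis we may assume
that $D_{\rm nil}$ has norm at most $\mu+\kappa$ on $F_\mu$. Then
\[
\|s^{\tD}u\|\le\|u\|\qquad(0<s\le1).\tag{2.1}
\]

\begin{lmm}
For each $\ell$ there is $N$ such that every homogeneous vector of degree greater
than $N$ is a sum of vectors $a(-m)u$ with $a\in S$ and $m\ge\ell$.
\end{lmm}

\pr By (ii), $F$ is spanned by vectors $X\bar Xw$, where $w$ is one of finitely many
homogeneous generators and $X,\bar X$ are monomials for $V,\bar V$ with strictly
increasing indices. These indices are bounded above. Only finitely many such
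vectors have all indices greater than $-\ell$. Each of the others has the required
form, since $X$ and $\bar X$ commute.\prend

Set $\widehat F=\prod F_\mu$ and $F'=\bigoplus F_\mu^*$, and let $P_\mu$ be the
projection to $F_\mu$. Limits and integrals in $\widehat F$ are understood after
pairing with $F'$. A {\bf configuration} is a finite set $\xi=\{(u_i,z_i)\}$ with
$u_i\in F$ and distinct $z_i\in\C$. For $x\in\C$ and $s>0$ we put
$x+s\cdot\xi=\{(s^Du_i,x+sz_i)\}$.

\begin{dfn}
A {\bf full theory} on $F$ assigns to each configuration a vector
$\Psi(\xi)\in\widehat F$, multilinear in the $u_i$ and real analytic in the $z_i$,
with the following properties.

{\rm(F1)} $\Psi(\emptyset)={\bf1}$ and $\Psi(\{(u,0)\})=u$. Applying
$\partial_{z_i}$ or $\partial_{\bar z_i}$ replaces $u_i$ by $L(-1)u_i$ or
$\bar L(-1)u_i$.

{\rm(F2)} $\Psi(x+s\cdot\xi)=e^{xL(-1)+\bar x\bar L(-1)}s^D\Psi(\xi)$.

{\rm(F3)} If $x$ is not a point of $\xi'$, then for small $s$
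\[
\Psi((x+s\cdot\xi)\cup\xi')=\sum_\mu\Psi(\{(s^DP_\mu\Psi(\xi),x)\}\cup\xi').
\]
As a series in $s^\mu(\log s)^k$, the right side converges absolutely, locally
uniformly in the points of $\xi'$.

{\rm(F4)} For $a\in V$, the function $y\mapsto\Psi(\{(a,y)\}\cup\xi)$ is rational.
Its expansion at $z_j$ is obtained by replacing $u_j$ by $Y(a,y-z_j)u_j$ in
$\Psi(\xi)$, and its expansion at $\infty$ is $Y(a,y)\Psi(\xi)$. The same holds for
$a\in\bar V$ with conjugate variables.
\end{dfn}

The usual correlation functions are the numbers $\langle w',\Psi(\xi)\rangle$,
where $w'\in F'$ is the vacuum functional.

\begin{rmk}
These are the usual properties of a full field algebra, with Jordan blocks allowed
as in \cite{GK}. The diagonal theory of a simple, self-dual, rational and
$C_2$-cofinite $V$ of CFT type is an example \cite{HK}; see also
\cite[Theorem 3.9]{Mo} for the convergence of the expansions. This includes all
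diagonal Virasoro minimal models.
\end{rmk}

\section{$n$-point functions and uniform differential equations}

Fix $w'\in F'$ and $\delta\ge0$. Let $z_1,\dots,z_n$ be distinct points, $n\ge2$,
and set $d_j=\min_{i\ne j}|z_i-z_j|$. Constants in this section never depend on $n$
or on the points.

In (F4), the order of the pole of $\langle w',\Psi(\{(a,y)\}\cup\xi)\rangle$ at
infinity is bounded in terms of $w'$ alone. Multiply by $(y-z_i)^{-m}$ and add the
residues. We find $\ell\ge\max(2H,3)$ such that
$G=\langle w',\Psi(\cdot)\rangle$, regarded as a multilinear form in the fields,
satisfies
\[
G(\dots a(-m)u_i\dots)=-\sum_{j\ne i}\sum_{k\ge0}\binom{-m}{k}(z_j-z_i)^{-m-k}
G(\dots u_i\dots a(k)u_j\dots)\tag{3.1}
\]
for all $m\ge\ell$ and $a\in V$. For $a\in\bar V$ the coordinates are conjugated.
Fix $N\ge\delta+H+3$ as in Lemma 2.1. For each basis vector of degree greater than
$N$, fix a homogeneous expression as in that lemma.

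For $I\subseteq\{1,\dots,n\}$ and $r>0$, put $x_j=z_j/r$ and
$\eta_j=\max(1,d_j/r)$, and define
\[
G_{I,r}\Big(\bigotimes_{j\in I}b_j\Big)=
\big\langle w',\Psi(\{(r^{\tD}\eta_j^{D_{\rm nil}}b_j,z_j)\}_{j\in I})\big\rangle .
\]
This form satisfies (3.1) with $x_j$ in place of $z_j$. We give $F^{\otimes I}$ the
$\ell^1$-norm in which a tensor $b=\bigotimes b_j$ of basis vectors has norm
\[
\|b\|=\prod_{j\in I}K^{|b_j|}\eta_j^{-\min(|b_j|,\delta)} .
\]
The constant $K\ge1$ will be chosen below. Call a factor $b_j$ {\bf high} if
$|b_j|>N$. Let $E_0$ be the span of the basis tensors with no high factor, and let
$\|G_{I,r}\|$ be the norm of the restriction to $E_0$.

We call $r$ {\bf admissible} for $I$ if $|z_i-z_j|\ge r$ for distinct $i,j\in I$.
In this case
\[
\eta_i,\eta_j\le|x_i-x_j|,\qquad\sum_{j\in I\setminus\{i\}}|x_i-x_j|^{-3}\le C_0
\tag{3.2}
\]
with an absolute constant $C_0$.

If $b_i$ is high, insert its chosen expression and apply (3.1). This gives a vector
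$\tau_ib=\sum_{j\ne i}\tau_{ij}b$ with $G_{I,r}(\tau_ib)=G_{I,r}(b)$. In
$\tau_{ij}b$ the degree at $i$ has dropped by at least $2H$, the degree at $j$ has
risen by less than $H$, and the other factors are unchanged.

\begin{lmm}
If all $|b_j|\le M$ and $\eta_i,\eta_j\le2|x_i-x_j|$, then
\[
\|\tau_{ij}b\|\le C_MK^{-1}|x_i-x_j|^{-3}\|b\| ,
\]
where $C_M$ does not depend on $K$.
\end{lmm}

\pr Only boundedly many $a,m,k$ and vectors occur. Consider the term in which
$a(-m)u$ at $i$ and $b_j$ at $j$ are replaced by $u$ and $a(k)b_j$. The total degree
drops by $m+k$, which gives a factor at most $K^{-1}$. Since $|u|>N-H-m+1$, we have
$\delta-|u|\le m-3$. Thus the weight at $i$ contributes at most $\eta_i^{m-3}$. The
degree at $j$ drops by at most $k$, so the weight at $j$ contributes at most
$\eta_j^k$. Finally,
$|x_i-x_j|^{-m-k}\eta_i^{m-3}\eta_j^k\le2^{m+k}|x_i-x_j|^{-3}$.\prend

\begin{lmm}
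Let $K\ge2C_0C_{N+H}$ and let $r$ be admissible for $I$. If $b$ has at most one high
factor and its degree is at most $M$, then
$|G_{I,r}(b)|\le C'_M\|G_{I,r}\|\,\|b\|$.
\end{lmm}

\pr Set $p_j(b)=\lceil\max(|b_j|-N,0)/H\rceil$. Let $Y_p$ be the maximum of
$|G_{I,r}(b)|/\|b\|$ over the finitely many basis tensors with $\sum p_j(b)\le p$.
Suppose that $\sum p_j(b)=p\ge1$.

If some $p_i(b)\ge2$, then $\tau_i$ lowers $p_i$ by at least $2$ and, in each term,
raises one other $p_j$ by at most $1$. The ratio for $b$ is then at most
$C_0C_{N+pH}Y_{p-1}$, by Lemma 3.1 and (3.2). Otherwise all degrees are at most
$N+H$. Applying $\tau_i$ at a high factor does not increase $\sum p_j$, and the
ratio is at most $Y_p/2$. Hence $Y_p\le\max(1,C_0C_{N+pH})Y_{p-1}$. Since
$Y_0=\|G_{I,r}\|$, the lemma follows.\prend

We now let two closest points collide. Suppose that $1,2\in I$ and that
$r=|z_1-z_2|$ is admissible for $I$. Then $\eta_1=\eta_2=1$. Since only differences
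occur in (3.1), we translate the $x_j$ so that $x_2=0$ and $x_1=\epsilon$, where
$|\epsilon|=1$. Put $\xi_b=\{(b_1,\epsilon),(b_2,0)\}$, and for $0<s\le1$ define
\[
f_s(b)=r^{2\kappa}\big\langle w',\Psi\big((z_2+rs\cdot\xi_b)\cup
\{(r^{\tD}\eta_j^{D_{\rm nil}}b_j,z_j)\}_{j\in I\setminus\{1,2\}}\big)\big\rangle .
\]
Thus $f_1=G_{I,r}$.

\begin{lmm}
If $K$ is large enough, then $f_s$ satisfies $s\,\partial_sf_s=f_s\circ A(s)$ on
$E_0$. Here $A(s)\in{\rm End}(E_0)$ is holomorphic near
$\Omega=\{|s|\le1/2\}\cup[0,1]$, and $\|A(s)\|\le C_1$ on $\Omega$.
\end{lmm}

\pr By (F1), $s\partial_sf_s=f_s\circ D_{12}$, where
\[
D_{12}=D^{(1)}+D^{(2)}+\epsilon L(-1)^{(1)}+\bar\epsilon\bar L(-1)^{(1)}
\]
and a superscript indicates the factor acted on. Let $E_1$ be the span of the basis
tensors with exactly one high factor, this factor having degree at most $N+H$. Then
$D_{12}$ maps $E_0$ to $E_0\oplus E_1$ with norm at most $CK$.

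Applying the Ward identity at the high factor gives a map
$\tau(s):E_1\to E_0\oplus E_1$ with $f_s\circ\tau(s)=f_s$. Indeed, in each term the
old high factor ceases to be high and at most one new one appears. For a mode of
weight $h$, the coefficients of $\tau(s)$ are as follows. If $\{i,j\}=\{1,2\}$, they
are the same as at $s=1$. In the other cases they are those of (3.1), with
$x_1,\bar x_1$ replaced by $s\epsilon,s\bar\epsilon$, multiplied by
\[
s^{h+m-1}\ \text{ if }i\in\{1,2\},\qquad s^{k+1-h}\ \text{ if }j\in\{1,2\},\qquad
1\ \text{ otherwise.}
\]

We remove the negative powers of $s$. Let $\Theta$ multiply a basis tensor by $s^H$
if it has a high factor outside $\{1,2\}$, and fix the other basis tensors. Since
$h\le H\le h+m-1$, only nonnegative powers of $s$ occur in
$\sigma=\Theta^{-1}\tau(s)\Theta$.

For $s\in\Omega$ and $j\ne1,2$, both $|x_j-s\epsilon|$ and
$|\bar x_j-s\bar\epsilon|$ are at least $\frac12\min(|x_j|,|x_j-\epsilon|)$. Hence
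the estimate of Lemma 3.1 applies, and (3.2) gives $\|\sigma\|\le C/K$. We fix $K$
so that this is at most $1/2$ and Lemma 3.2 holds.

Let $\sigma_0,\sigma_1$ be the components of $\sigma$ in $E_0,E_1$. On $E_1$ we have
$f_s\Theta=f_s\sigma_0+f_s\Theta\sigma_1$, and so
$f_s\Theta=f_s\sigma_0(1-\sigma_1)^{-1}$. Since $\Theta$ fixes $D_{12}E_0$, we may
take
\[
A(s)=\big(1_{E_0}\oplus\sigma_0(1-\sigma_1)^{-1}\big)D_{12}.
\]
\prend

\begin{prn}
In this situation, $\|G_{I,r}\|\le Cr^\kappa\|G_{I\setminus\{1\},r}\|$.
\end{prn}

\pr Write $G'=G_{I\setminus\{1\},r}$. By (F3), for small $s$,
\[
f_s(b)=r^\kappa\sum_\mu G'\Big(s^DP_\mu\Psi(\xi_b)\otimes\bigotimes_{j\ne1,2}b_j\Big)
=\sum_\mu\sum_{k<k_0}s^\mu(\log s)^kf_{\mu,k}(b).
\]
Let $y_\mu$ be the largest of the norms of the $f_{\mu,k}$ on $E_0$, and put
$M=k_0+2C_1$. For $\mu\le M$ the vectors $P_\mu\Psi(\xi_b)$ are bounded uniformly in
$b_1,b_2$ and $\epsilon$. Lemma 3.2 therefore gives
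\[
y_\mu\le Cr^\kappa\|G'\|\,4^\mu\tag{3.3}
\]
for $\mu\le M$. Write $A(s)=\sum A_qs^q$, so that $\|A_q\|\le C_12^q$. The
differential equation reads
\[
\mu f_{\mu,k}+(k+1)f_{\mu,k+1}=\sum_{q\ge0}f_{\mu-q,k}A_q .
\]
For $\mu>M$ it implies $y_\mu\le\sum_{q\ge1}2^qy_{\mu-q}$. By induction, (3.3) holds
for all $\mu$ with the same constant. The series thus represents $f_s$ for $s<1/4$,
and $\|f_{1/8}\|\le Cr^\kappa\|G'\|$. Integrating the equation from $1/8$ to $1$
costs a factor of at most $8^{C_1}$.\prend

For $2\le j\le n$, let $\rho_j$ be the largest number $s$ such that some $j$ of the
points have mutual distances at least $s$.

\begin{thm}
Given $w'$, $\delta$ and $R$, there is $C$ with the following property. For all
$n\ge2$, all distinct points with $|z_j|\le R$, and all $u_j$ whose components have
degree at most $\delta$,
\[
|\langle w',\Psi(\{(u_j,z_j)\})\rangle|\le
C^n\prod_{j=1}^n\|d_j^{-\tD}u_j\|\prod_{j=2}^n\rho_j^{\kappa}.
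\]
\end{thm}

\pr By definition, $\|G_{I,r}\|$ is the norm of the multilinear form
$\langle w',\Psi(\{(u_j,z_j)\}_{j\in I})\rangle$ on fields of degree at most $N$,
when a homogeneous $u$ at $z_j$ is given the norm
\[
K^{|u|}\,\eta_j^{\max(|u|-\delta,0)}\,\|\max(r,d_j)^{-\tD}u\| .\tag{3.4}
\]
By (2.1), this norm does not increase with $r$. Hence $\|G_{I,r}\|$ does not
decrease with $r$.

Start with $I_n=\{1,\dots,n\}$. Let $r_j$ be the least distance between points of
$I_j$, and obtain $I_{j-1}$ by deleting one point of a closest pair. Then
$r_n\le\cdots\le r_2\le2R$ and $r_j\le\rho_j$. Proposition 3.4 and monotonicity give
\[
\|G_{I_n,r_n}\|\le C^{n-1}\|G_{I_1,2R}\|\prod_{j=2}^n\rho_j^\kappa .
\]
The one-point norm $\|G_{I_1,2R}\|$ is bounded by (F1) and (F2). Finally
$r_n\le d_j$, so for $r=r_n$ and $|u|\le\delta$ the norm (3.4) is at most
$K^\delta\|d_j^{-\tD}u\|$.\prend

Comparison of areas gives $\rho_j\le4R/\sqrt j$. This proves part (1) of the Main
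Theorem.

\section{Observables and their products}

To renormalize, we need a bound on the remainder of an operator product expansion
that does not depend on the other fields present. We obtain it from an operator
identity. For homogeneous $a$, write $a[m]=a(\wt(a)-1+m)$ and $o(a)=a[0]$. Fix an
integer $j\ge\kappa+3$. Let $J$ be the span of the operators
\[
\sum_{m\ge j}c(m)\,a[-m]\,b[m]
\]
on $F$, where $a,b\in V$ are homogeneous and $c$ has polynomial growth. Define
$\bar J$ from $\bar V$ in the same way. The next lemma is an operator form of the
finite dimensionality of higher Zhu algebras (cf.\ \cite{DLM}, \cite{M1}).

\begin{lmm}
There is a nonzero polynomial $P$ with $P(D)\in(J+\bar J)\,\C[L(0),\bar L(0)]$.
\end{lmm}

\pr For $0\le m\le j$, the Jacobi identity gives, modulo $J$,
\[
\sum_{i\ge0}\binom{\wt(a)-1+j}{i}o\big(a(i-j-m)b\big)\equiv
\sum_{i\ge0}(-1)^i\binom{-j-m}{i}a[-m-i]\,b[m+i].
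\]
For $m=j$ the right side lies in $J$. Thus $o(a(-2j)b)$ is congruent to a sum of
zero modes of vectors of smaller weight. By (ii) the vectors $a(-2j)b$ span a graded
subspace of finite codimension in $V$, so $(o(V)+J)/J$ is finite dimensional.

Descending induction on $m$ gives $a[-m]b[m]\in o(V)+J$. In particular
$L(0)o(V)\subseteq o(V)+J$, and all powers of $L(0)$ lie in $o(V)+J\,\C[L(0)]$.
Hence $p(L(0))\in J\,\C[L(0)]$ for some polynomial $p\ne0$. Similarly we obtain
$\bar p$. Since $\C[x,y]/(p(x),\bar p(y))$ is finite dimensional, some $P(x+y)$
vanishes in it.\prend

Fix one such expression for $P(D)$. Choose $\delta\ge2+\kappa$ at least as large as
the degrees of the vectors $a,b$ occurring in it.

For a configuration $\xi$ of $m\ge1$ points, set $\rho_1=\infty$, and set
$d_1=\infty$ if $m=1$. Define
\[
W_r(\xi)=\prod_{i=1}^m\|\min(d_i,r)^{-\tD}u_i\|\prod_{i=1}^m\min(\rho_i,r)^\kappa .
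\]
For one point this is $\|r^{-D}u_1\|$. Let $\CN_\xi(s)=\#\{i\mid\rho_i\ge s\}$. It
is the largest number of points of $\xi$ with mutual distances at least $s$.

\begin{lmm}
{\rm(1)} $W_{sr}(x+s\cdot\xi)=W_r(\xi)$.

{\rm(2)} If ${\rm dist}(\xi,\xi')\ge r$, then $W_r(\xi\cup\xi')=W_r(\xi)W_r(\xi')$.

{\rm(3)} If $r\le r'$, then
$W_{r'}(\xi)\le W_r(\xi)\exp\big(\kappa\int_r^{r'}\CN_\xi(s)\,ds/s\big)$.

{\rm(4)} For points in a fixed disc and fields of bounded degree,
$|\langle w',\Psi(\xi)\rangle|\le C^mW_1(\xi)$.
\end{lmm}

\pr (1) is immediate. For (2) and (3), use (2.1) and
\[
\prod_i\min(\rho_i,r)=r^m\exp\Big(-\int_0^r(m-\CN_\xi(s))\,ds/s\Big),
\]
noting in (2) that $\CN_{\xi\cup\xi'}(s)=\CN_\xi(s)+\CN_{\xi'}(s)$ for $s\le r$.
Assertion (4) follows from Theorem 3.5 and (3).\prend

When the number of points, the degrees and $|\log(r'/r)|$ are bounded, $W_r$ and
$W_{r'}$ agree up to bounded factors. We use this without comment.

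\begin{dfn}
Let $U\subset\C$ be bounded and open. An {\bf observable} $O\in\CA_m(U)$ is a
function on configurations $\xi'$ outside $\overline U$ of the form
\[
O(\xi')=\int\Psi(\xi\cup\xi')\,d\nu(\xi).
\]
Here $\nu$ is a positive measure on nonempty configurations of at most $m$ points of
$U$, with fields of degree at most $\delta$, such that $\int W_r\,d\nu<\infty$. The
infimum of $\int W_r\,d\nu$ over all such representations is denoted by $\|O\|_r$.
\end{dfn}

The integral converges by Lemma 4.2. A series in $\CA_m(U)$ with summable norms has
its sum in $\CA_m(U)$, and enlarging $U$ or $m$ does not increase the norm. By (F2),
translations and dilations act on observables through their measures. We write $O^x$
for the translate of $O$ by $x$, and $v(x)$ for the insertion of $v\in F$ at $x$.

Suppose that $O\in\CA_m(U)$, $O'\in\CA_{m'}(U')$ and ${\rm dist}(U,U')\ge r$. The
product measure defines $OO'\in\CA_{m+m'}(U\cup U')$. By Fubini's theorem it does
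not depend on the representations, and
\[
\|OO'\|_r\le\|O\|_r\|O'\|_r.\tag{4.1}
\]
We write $B(x,r)$ for the open disc.

\begin{prn}
There is $m_0$ with the following property. Let $O\in\CA_m(B(0,\rho))$ and
$v=\sum_{\mu\le2}P_\mu O(\emptyset)$. Then $\|\rho^{-D}v\|\le C\|O\|_\rho$. If
$\rho\le e^{-3}r$, then in $\CA_{m+m_0}(B(0,r))$ we have
\[
\|O-v(0)\|_r\le C(\rho/r)^2\|O\|_\rho .
\]
The constant $C$ depends on $m$, but not on $O$, $\rho$ or $r$.
\end{prn}

\pr The first bound follows from (F2) and Lemma 4.2 (1), (4). For the second we may
rescale to $r=1$ and treat one configuration at a time. So let $\xi$ lie in
$B(0,1)$, put $v=\sum_{\mu\le2}P_\mu\Psi(\xi)$, and for $s\le e^{-3}$ set
\[
R_s(\xi')=\Psi(s\cdot\xi\cup\xi')-\Psi(\{(s^Dv,0)\}\cup\xi').
\]
We construct a measure representing $R_s$, measurably in $\xi$, which shows that
$\|R_s\|_1\le Cs^2W_1(\xi)$.

Write each mode in the expression for $P(D)$ as a contour integral, using (F4). An
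element of $J$ becomes a double integral of $a(y)b(y')$ against the kernel
\[
\sum_{k\ge j}c(k)\,y^{\wt(a)-1-k}\,y'^{\,\wt(b)-1+k}.
\]
Take $|y|=1/2$. Put $y'$, and the Virasoro fields representing the factors
$L(0),\bar L(0)$, on nested circles whose radii are fixed distinct multiples of $s$
between $2s$ and $3s$. Let $E_s$ be the observable obtained by adding these
insertions to $s\cdot\xi$. At most $m_0$ points are added, where $m_0$ depends only
on the expression for $P(D)$.

We claim that $P(s\partial_s)R_s=E_s$. We have $P(D)v=0$, since $b[k]v=0$ for
$k\ge j>2+\kappa$. Fix the circles belonging to a value $s_1$. For small $s$ the
claim follows from (F3), term by term. Both sides are analytic for $0<s\le s_1$, so
it holds at $s_1$.

Next we estimate $E_s$. At scale $s$, a chiral field $b$ contributes $Cs^{-\wt(b)}$
to $W_s$. This cancels against $|y'|^{\wt(b)-1}|dy'|$, and the same is true for the
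Virasoro fields. What remains of the kernel is $\sum_{k\ge j}|c(k)|(6s)^k=O(s^j)$.
All points except $y$ lie within $3s$ of $0$, so passing to scale $1$ costs
$Cs^{-\kappa}$ by Lemma 4.2 (3). Hence $\|E_s\|_1\le Cs^3W_1(\xi)$.

Choose $\beta\in(2,3)$ so that no dimension lies in $(2,\beta]$ and no root of $P$
has real part $\beta$. Put $s=e^{-t}$, $\tilde R(t)=s^{-\beta}R_s$,
$\tilde E(t)=s^{-\beta}E_s$ and $Q=P(\beta-\partial_t)$. Then $Q\tilde R=\tilde E$.
The operator $Q$ has a fundamental solution $\Gamma$ that is smooth away from $0$
and decays exponentially at $\pm\infty$, together with its derivatives. For each
$\xi'$ and $w'$, the function $\tilde R$ and its derivatives are bounded for
$t\ge3$, by (F3).

Let $\vartheta$ be smooth, equal to $0$ for $t\le3$ and to $1$ for $t\ge4$. Then
$\vartheta\tilde R=\Gamma*Q(\vartheta\tilde R)$. Integrate by parts in the terms
containing derivatives of $\vartheta$. For $t\ge5$ we obtain
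\[
\tilde R(t)=\int_3^\infty\Gamma(t-t')\vartheta(t')\tilde E(t')\,dt'
+\int_3^4k(t,t')\tilde R(t')\,dt'
\]
with a bounded scalar kernel $k$ that does not depend on $\xi$, $\xi'$ or $w'$. Now
$\|\tilde E(t')\|_1\le CW_1(\xi)$ for all $t'\ge3$. By the first assertion, also
$\|\tilde R(t')\|_1\le CW_1(\xi)$ for $3\le t'\le5$. Therefore
$\|R_s\|_1\le Cs^\beta W_1(\xi)$.\prend

\section{Renormalized products}

Fix $\phi\in F_\Delta$ with $\Delta<2$. For $f\in C_c^\infty(\C^n)$, let
$X(f)\subset\C$ be the union of the $n$ projections of the support of $f$. Put
$\|f\|_{p,r}=\max_{|\alpha|\le p}r^{|\alpha|}\sup|\partial^\alpha f|$, where $\alpha$
is a multi-index in the $2n$ real coordinates.

\begin{dfn}[cf.\ \cite{EG}, \cite{NST}]
Let $\gamma>0$. A {\bf renormalization} of $\phi$ with exponent $\gamma$ assigns to
each $f\in C_c^\infty(\C^n)$, $n\ge1$, an $\widehat F$-valued function $T_n(f)$ on
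configurations outside $X(f)$. It is linear in $f$, invariant under permutations of
the variables and covariant under translations, and it satisfies the following.

{\rm(R1)} $T_1(f)=\int f(z)\phi(z)\,d^2z$.

{\rm(R2)} There is $m_1$ such that for each $n$, each compact $X\subset\C$ and each
bounded open $U\supset X$, there are $p,C$ with
\[
T_n(f)\in\CA_{m_1n}(x+rU),\qquad\|T_n(f)\|_r\le Cr^{n\gamma}\|f\|_{p,r}
\]
whenever $0<r\le1$ and $X(f)\subseteq x+rX$.

{\rm(R3)} If $X(f)\cap X(f')=\emptyset$, then
$T_{n+n'}(f\otimes f')=T_n(f)T_{n'}(f')$, the product being taken in any
neighborhoods with disjoint closures.
\end{dfn}

Thus $T_n$ extends $\phi(z_1)\cdots\phi(z_n)$ to coinciding points, and (R2)
expresses locality and power counting. Nothing is assumed about the dependence of
$p$ and $C$ on $n$.

From now on $\chi\ge0$ is a smooth function supported in $B(0,1)$ with
$\sum_{y\in\Z^2}\chi(z-y)=1$. In particular $\int\chi=1$.

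\begin{thm}
There is a renormalization of $\phi$ which has exponent $\gamma$ for every
$0<\gamma<2-\Delta$.
\end{thm}

\pr We construct $T_n$ by induction, using configurations of at most $(m_0+1)n-m_0$
points. The case $n=1$ is clear. Let $n\ge2$. Constants in this proof may depend on
$n$.

{\it Step 1: away from the diagonal.} A point outside the diagonal
$z_1=\cdots=z_n$ has a neighborhood which is a product of small squares, such that
the doubled squares indexed by some nonempty proper subset $I$ are at positive
distance from the others. Let $f$ be supported in this neighborhood. Fourier
expansion on the doubled squares, followed by cutoffs, gives
$f=\sum f_k\otimes f'_k$ in the variables $I$ and $I^c$, with
$\sum\|f_k\|_{p,1}\|f'_k\|_{p,1}\le C\|f\|_{p',1}$ for some $p'$. Define
$T^0(f)=\sum T(f_k)T(f'_k)$.

For given $\xi'$ and $w'$, and squares avoiding $\xi'$, this is the unique
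distribution with the prescribed values on tensor products. Where the charts for $I$
and $I'$ overlap, (R3) in lower orders expresses both definitions as the product over
the common refinement of the two partitions. So they agree, and $T^0(f)$ is defined
for all $f$ supported off the diagonal.

A finite partition of unity, rescaled by $r$, now gives the following by (4.1) and
(R2). If $X(f)\subseteq x+rX$ and $\max|z_i-z_j|\ge cr$ on the support of $f$, then
\[
\|T^0(f)\|_r\le Cr^{n\gamma}\|f\|_{p,r}\quad\text{in }\CA_{(m_0+1)n-2m_0}(x+rU),
\tag{5.1}
\]
where $p,C$ depend on $X,U,c$.

{\it Step 2: the counterterms.} Let $\theta$ be a smooth symmetric function of the
differences $z_i-z_j$, equal to $1$ if $\max|z_i-z_j|\le1/2$ and to $0$ if
$\max|z_i-z_j|\ge1$. Put $\theta_k(z)=\theta(2^kz)$ and
$\psi_k=\theta_k-\theta_{k+1}$. Let $\zeta$ be the barycenter of $z_1,\dots,z_n$, and
fix an integer $q\ge\kappa+2$. For $k\ge0$ and $|\alpha|\le q$, set
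\[
h_{k,\alpha}(z)=4^k\chi(2^k\zeta)\psi_k(z)\,z^\alpha/\alpha!,\qquad
O_{k,\alpha}=T^0(h_{k,\alpha}).
\]
We abbreviate $\rho=2^{-k}$. By (5.1), $O_{k,\alpha}$ is an observable in
$B(0,3\rho)$ with $\|O_{k,\alpha}\|_\rho\le C\rho^{n\gamma+|\alpha|-2}$. For
$\mu\le2$, put $v_{k,\alpha,\mu}=P_\mu O_{k,\alpha}(\emptyset)$ and
\[
S_{k,\alpha,\mu}(f)=\int(\partial^\alpha f)(x,\dots,x)\,v_{k,\alpha,\mu}(x)\,d^2x .
\]
Call $(\alpha,\mu)$ divergent if $n(2-\Delta)+|\alpha|+\mu\le2$. We define
\[
T_n(f)=\lim_{l\to\infty}\Big(T^0((1-\theta_l)f)
-\sum_{0\le k<l}\ \sum_{(\alpha,\mu)\ {\rm divergent}}S_{k,\alpha,\mu}(f)\Big).
\tag{5.2}
\]

{\it Step 3: convergence and {\rm(R2)}.} Let $X(f)\subseteq x_0+rX$, and normalize
$\|f\|_{p,r}=1$ with $p$ large. Since $r\le1$, it suffices to treat $\gamma$ close to
$2-\Delta$. By the first assertion of Proposition 4.4,
\[
\|S_{k,\alpha,\mu}(f)\|_r\le
Cr^{n\gamma}(\rho/r)^{n\gamma+|\alpha|+\mu-2}(1+|\log(\rho/r)|)^{k_0}.\tag{5.3}
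\]
The exponent of $\rho/r$ is negative for the divergent pairs and positive for the
others.

Choose $k_1$ with $cr/2<2^{-k_1}\le cr$, where $c$ is small in terms of $X$ and $U$.
By (5.1) and (5.3), the term $T^0((1-\theta_{k_1})f)$ and the counterterms with
$k<k_1$ have total norm $O(r^{n\gamma})$. For $k\ge k_1$, put
\[
g_k(z)=\psi_k(z)f(z)-\sum_\alpha\int(\partial^\alpha f)(x,\dots,x)\,
h_{k,\alpha}(z_1-x,\dots,z_n-x)\,d^2x .
\]
The increment of (5.2) from $l=k$ to $l=k+1$ equals
\[
T^0(g_k)+\sum_\alpha\int(\partial^\alpha f)(x,\dots,x)
\Big(O_{k,\alpha}^x-\sum_{\mu\le2}v_{k,\alpha,\mu}(x)\Big)d^2x
+\sum_{\rm not\ divergent}S_{k,\alpha,\mu}(f).
\]

By Taylor's formula, the norms of $g_k$ at scale $\rho$ needed in (5.1) are
$O((\rho/r)^{q+1})$. The functions $\chi(2^k\zeta-y)$ cut $g_k$ into $O((r/\rho)^2)$
pieces, each with all variables in a disc of radius $2\rho$. Apply (5.1) to each
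piece at scale $\rho$, and then pass to scale $r$ at the cost $C(r/\rho)^\kappa$.
Since $q\ge\kappa+2$, this gives $\|T^0(g_k)\|_r\le C\rho^{n\gamma}$.

By Proposition 4.4, each integral in the second term has norm at most
\[
Cr^{2-|\alpha|}(\rho/r)^2\rho^{n\gamma+|\alpha|-2}\le C\rho^{n\gamma},
\]
and it uses at most $m_0$ additional points. The third term is bounded by (5.3).
Summing over $k\ge k_1$ gives $O(r^{n\gamma})$. Hence the limit exists and satisfies
(R2).

The construction respects permutations and translations. If $f$ vanishes near the
diagonal, then $T_n(f)=T^0(f)$, which proves (R3).\prend

\begin{rmk}
There are no counterterms for $n>(2+\kappa)/(2-\Delta)$. At each step we may add a
symmetric sum of finite counterterms
$\int(\partial^\alpha f)(x,\dots,x)v(x)\,d^2x$, with $v\in F_\mu$ and $(\alpha,\mu)$
divergent. Such a term has norm $O(r^{2-|\alpha|-\mu}(1+|\log r|)^{k_0})$, so (R2) is
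preserved. The next theorem applies to all these choices.
\end{rmk}

\section{Application to perturbation series}

\subsection{Relevant perturbations in the plane}

\begin{thm}
Let $(T_n)$ be any renormalization of $\phi$ with exponent $\gamma$. Let
$g\in C_c^\infty(\C)$ and $w'\in F'$, and let $\xi'$ be a configuration outside the
support of $g$. Then there is $C$ such that
\[
|\langle w',T_n(g^{\otimes n})(\xi')\rangle|\le C^n(n!)^{1-\gamma/2}\qquad(n\ge1).
\]
In particular, $\sum_n(-\lambda)^n\langle w',T_n(g^{\otimes n})(\xi')\rangle/n!$ is
entire, of order at most $2/\gamma$.
\end{thm}

\pr Choose numbers $M_q>0$ bounding the derivatives of $g$ of order $q$. We take
them to increase so fast that $\sum_{k<q}\binom qkM_k\|\chi\|_{q,1}\le M_q$. An
{\it $r$-bump at $x$} is a smooth function supported in $\overline{B(x,r)}$ with
$|\partial^\alpha f|\le M_{|\alpha|}r^{-|\alpha|}$ for all $\alpha$. If $f$ is an
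$r$-bump and $r'\le r$, Leibniz's rule shows that $\frac12f(z)\chi((z-y)/r')$ is an
$r'$-bump at $y$. The same holds for $f=g$ and $r'\le1$.

For ${\bf x}\in(r\Z^2)^n$, let ${\bf x}!$ be the product of the factorials of the
multiplicities of its entries. Join two indices $i,j$ if $|x_i-x_j|\le7r$; this
defines the {\it components} of ${\bf x}$. Set $U({\bf x},r)=\bigcup B(x_i,3r)$. The
sets $U$ of distinct components are at distance at least $r$.

Let $t_n$ be the least number such that
\[
\|T_n(f_1\otimes\cdots\otimes f_n)\|_r\le t_n\,r^{n\gamma}\,{\bf x}!
\quad\text{in }\CA_{m_1n}(U({\bf x},r))\tag{6.1}
\]
for all $r\le1$, all connected ${\bf x}\in(r\Z^2)^n$ and all $r$-bumps $f_i$ at
$x_i$. Up to translation and scaling there are finitely many such ${\bf x}$, so
$t_n<\infty$ by (R2). We first show that $t_n$ grows at most exponentially.

Let $L\ge3$ and $r'=r/L$. The constants $C$ below are independent of $n$ and $L$.
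Subdivide each $f_i$ at scale $r'$. Then $T_n(f_1\otimes\cdots\otimes f_n)$ becomes
$2^n$ times a sum of terms built from $r'$-bumps, indexed by the
${\bf y}\in(r'\Z^2)^n$ with $|y_i-x_i|\le2r$. We have
$U({\bf y},r')\subseteq U({\bf x},r)$.

Suppose that ${\bf y}$ has components of sizes $n_1,\dots,n_k$. By (R3) and (4.1),
its term has norm at most $t_{n_1}\cdots t_{n_k}r'^{\,n\gamma}{\bf y}!$ at scale
$r'$. Each configuration $\xi$ in the product representation lies on $k$ connected
unions of segments, of total length at most $(7+3m_1)nr'$. A connected union of
segments of length $\Lambda$ contains at most $1+2\Lambda/s$ points with mutual
distances at least $s$. Hence $\CN_\xi(s)\le k+Cnr'/s$. By Lemma 4.2 (3), passing to
scale $r$ costs at most $L^{\kappa k}C^n$.

We now sum over ${\bf y}$. Fix one ${\bf y}$. The sum of ${\bf y}!$ over its allowed
rearrangements is the number of permutations $\pi$ with $|y_{\pi(i)}-x_i|\le2r$ for
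all $i$. Each $y_j$ is within $2r$ of at most $25$ points of $r\Z^2$, so this number
is at most $25^n{\bf x}!$.

It remains to count multisets. A component of size $n_i$ is determined by one of its
points and by its shape. There are at most $25nL^2$ choices for the point. There are
at most $C^{n_i}$ shapes, as one sees by walking around a spanning tree. The
components are unordered, and $n^k/k!\le e^n$. Altogether,
\[
t_n\le(C_2L^{-\gamma})^n\sum_{k\ge1}L^{(2+\kappa)k}
\sum_{n_1+\cdots+n_k=n}t_{n_1}\cdots t_{n_k}.\tag{6.2}
\]

Fix $n_0>2(2+\kappa)/\gamma$. Then choose $L$ so large that
$L^{2+\kappa}(C_2L^{-\gamma})^n\le4^{-n}$ for all $n>n_0$. Put
$t'_n=L^{2+\kappa}t_n$, and choose $C_3$ with $t'_n\le C_3^n$ for $n\le n_0$. If
$n>n_0$ and this bound holds below $n$, then (6.2) gives
\[
t'_n\le4^{-n}\big(t'_n+2^{n-1}C_3^n\big).
\]
Since $t'_n$ is finite, it follows that $t'_n\le C_3^n$. Thus $t_n\le C_3^n$ for all
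$n$.

Finally, subdivide $g$ at a scale $r$ that is small compared with the distance from
$\xi'$ to the support of $g$. The number of lattice sites involved is $A\le Cr^{-2}$.
For each ${\bf y}$, connected or not, the corresponding term has norm at most
$C_3^nr^{n\gamma}{\bf y}!$ at scale $r$. Moreover
\[
\sum_{\bf y}{\bf y}!=n!\binom{A+n-1}{n}\le n!\,2^{A+n}.
\]
All points lie in a fixed disc, so $\CN_{\xi\cup\xi'}(s)\le Cs^{-2}$ for $s\le1$.
Also $W_r(\xi')\le Cr^{-C}$. Lemma 4.2 (2)--(4) therefore gives
\[
|\langle w',T_n(g^{\otimes n})(\xi')\rangle|\le C^n\,n!\,r^{n\gamma}\,e^{C/r^2}.
\]
For large $n$, take $r=n^{-1/2}$ and use $n^n\ge n!$. The finitely many remaining $n$
are absorbed in $C$.\prend

Together with Theorem 5.2, this proves part (2) of the Main Theorem.

\subsection{Minimal models on the sphere}

Consider the diagonal Virasoro minimal model $M(p,q)$ with $|p-q|>1$. Its field
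$\phi$ of lowest dimension is a scalar primary field with
$\Delta=(1-(p-q)^2)/(2pq)<0$. In a stereographic coordinate, its correlation
functions on the round sphere are, up to the normalization of $\phi$,
\[
G_n(z_1,\dots,z_n)=\prod_i(1+|z_i|^2)^{\Delta}\,\langle\phi(z_1)\cdots\phi(z_n)\rangle .
\]
By M\"obius covariance they are invariant under rotations of the sphere. The
normalized partition function is
\[
Z(\lambda)=1+\sum_{n\ge1}\frac{(-\lambda)^n}{n!}\int_{(S^2)^n}G_n .
\]

\begin{thm}
We have $|G_n|\le C^n(n!)^{\Delta/2}$ at all configurations of distinct points.
Consequently $Z$ is entire and $|Z(\lambda)|\le C\exp(C|\lambda|^{2/(2-\Delta)})$.
\end{thm}

\pr We may assume $n\ge2$. Take $\kappa=-\Delta$, so that $\tD\phi=0$. Put
$R_i=(1+|z_i|^2)^{1/2}$. The mean of $\log(1+|z|^2)$ over the sphere is $1$. After a
rotation we may therefore assume $\prod R_i^2\le e^n$. Number the points so that
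$R_1\ge\cdots\ge R_n$. Applying Theorem 3.5 to the points $z_i/R_1$ and scaling back,
we get
\[
|G_n|\le|\langle\phi(z_1)\cdots\phi(z_n)\rangle|\le
C^nR_1^\kappa\prod_{j=2}^n\rho_j^\kappa .
\]
Among any $j\ge2$ of the points, at least $\lfloor j/2\rfloor+1$ lie in the disc of
radius $R_{\lceil j/2\rceil}$ about $0$. Comparing areas gives
$\rho_j\le6R_{\lceil j/2\rceil}/\sqrt j$. Hence $\prod\rho_j\le(6e)^n(n!)^{-1/2}$.
Since $R_1\le e^{n/2}$, the bound on $G_n$ follows. The $n$-th coefficient of $Z$ is
then at most $C^n(n!)^{-(2-\Delta)/2}$, which gives the bound on $Z$.\prend

For the Lee--Yang model $M(2,5)$ we have $\Delta=-2/5$, so the order is at most
$5/6$. Since this is less than $1$, Hadamard's theorem gives
$Z(\lambda)=\prod_k(1-\lambda/\lambda_k)$, where the $\lambda_k$ are the zeros of
$Z$. This is the analytic structure proposed in \cite{Za}.

\end{document}
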